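\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}\newcommand{\CC}{\mathbb{C}}
\newcommand{\mc}[1]{\mathcal{#1}}\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}\newcommand{\ind}{\mathbf{1}}
\newcommand{\D}{\mathbf{D}}\newcommand{\X}{\mathbf{X}}\newcommand{\Z}{\mathbf{Z}}
\newcommand{\vv}{\mathbf{v}}\newcommand{\pp}{\mathbf{p}}\newcommand{\cc}{\mathfrak{c}}

\begin{document}
\title[Scattering for DKG in the charge class]{Conditional large data scattering for the Dirac-Klein-Gordon system in the charge class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
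We prove that the Dirac-Klein-Gordon system in dimension $1+3$ is locally well-posed in the critical space $L^2\times H^{1/2}\times H^{-1/2}$ for all masses, with no additional Sobolev or angular regularity. A bounded solution can be continued as long as a space-time Lebesgue norm of the spinor is finite. For masses $0<m\le 2M$, this norm is finite exactly when the bounded solution scatters, and all small data scatter. The proof uses a cancellation in the second iterate between the two half-wave components of the spinor.
\end{abstract}
\maketitle

\section{Introduction}
We consider the Dirac-Klein-Gordon system
\begin{equation}\label{DKG}
\begin{split}
-i\gamma^\mu\partial_\mu\psi+M\psi&=\phi\psi,\\
\Box\phi+m^2\phi&=\overline\psi\psi,
\end{split}
\end{equation}
with unknowns $\psi:\RR^{1+3}\to\CC^4$ and $\phi:\RR^{1+3}\to\RR$. Here $\gamma^\mu$ are the Dirac matrices, $\overline\psi=\psi^\dagger\gamma^0$, and $M,m\ge0$. The system describes a fermion coupled to a meson field \cite{BD}. The charge $\|\psi(t)\|_{L^2}$ is conserved, and it is invariant under the scaling of the massless system. The natural space for $(\psi,\phi,\partial_t\phi)$ is therefore the \emph{charge class}
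\[
\mc H=L^2(\RR^3)\times H^{\frac12}(\RR^3)\times H^{-\frac12}(\RR^3).
\]
The purpose of this paper is to develop the local and the conditional global theory in $\mc H$ itself.

Earlier results require more regularity. Let $\mc H^s=\lr\nabla^{-s}\mc H$. D'Ancona, Foschi and Selberg \cite{DFS} found the null structure of \eqref{DKG} and proved local well-posedness in $\mc H^s$ for $s>0$. If $0<m<2M$, small data scatter in $\mc H^s$, $s>0$, by Bejenaru and Herr \cite{BH}, and in a critical Besov space with one angular derivative by Wang \cite{Wa}. Candy and Herr \cite{CH1} treated all positive masses in $\mc H$ with some angular regularity. Local well-posedness in $\mc H$ is listed as open in the recent paper \cite{Bo}.

The closest work to ours is \cite{CH2}. There, Candy and Herr show that a bounded maximal solution is global and scatters if $\lr\nabla^{-1/2}\psi\in L^4_{t,x}$. They assume either that $0<m<2M$ and the solution is bounded in $\mc H^s$ for a small $s>0$, or that $M,m>0$ and both the bound and the $L^4_{t,x}$ condition hold with a positive number of angular derivatives. See \cite{CHL} for a related result on the Hartree-type model.

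As in \cite{CH2}, an \emph{$\mc H$-solution} is a continuous $\mc H$-valued function which on compact time intervals is a uniform limit of classical solutions. Our main result reads as follows; the same statements hold backward in time.

\begin{theorem}\label{main}
Let $M,m\ge0$.
\begin{enumerate}
\item[(i)] Every datum in $\mc H$ generates a unique maximal $\mc H$-solution of \eqref{DKG}, defined on an open interval $(T_-,T_+)\ni0$. The flow is locally Lipschitz.
\item[(ii)] We have $T_+=\infty$ provided that
\begin{equation}\label{cond}
\|\lr\nabla^{-\frac12}\psi\|_{L^4([0,T_+)\times\RR^3)}<\infty\quad\text{and}\quad\liminf_{t\to T_+}\|(\phi,\partial_t\phi)(t)\|_{H^{\frac12}\times H^{-\frac12}}<\infty.
\end{equation}
\item[(iii)] If $0<m\le2M$, then \eqref{cond} holds if and only if $T_+=\infty$ and the solution scatters in $\mc H$ to a free solution as $t\to\infty$.
\end{enumerate}
\end{theorem}

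The first condition in \eqref{cond} cannot be omitted in (iii), because of the stationary states of \cite{EGS}.

\begin{corollary}\label{cor}
Let $0<m\le 2M$. The set of data whose solutions are global and scatter as $t\to\pm\infty$ is open in $\mc H$, and it contains every datum with $\psi(0)=0$. In particular, it contains all small data in $\mc H$. If a datum in this set belongs to $\mc H^s$, $0<s<1$, then the solution is continuous and scatters in $\mc H^s$.
\end{corollary}

Two questions are not settled here. We do not know whether the second condition in \eqref{cond} follows from the first. Also, for $m>2M$ we prove continuation but not scattering. Our main estimate is false in that range (Remark \ref{sharp}), and \cite{CH2} remains the best scattering criterion there.

Two logarithmic divergences have to be removed in $\mc H$. The first is the sum over the angle between the interacting waves. We handle it with $L^r$ norms on caps, $r<2$, as in the refined Strichartz inequalities of \cite{MVV,BV}. The second arises when two high frequencies produce a low frequency spinor, which then acts on another pair of waves. Each low frequency can contribute a term of unit size, for each of the two half-wave components. We show that the two contributions cancel up to a power of the frequency ratio (Proposition \ref{quart}). The idea of seeking a cancellation in the second iterate comes from work on the Maxwell-Klein-Gordon and Maxwell-Dirac systems \cite{MS,KST,DFS2}. The use of a small power of the $L^4_{t,x}$ norm in the nonlinear estimates is taken from \cite{CH2}.

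Section \ref{s:not} sets up the function spaces. Section \ref{s:loc} states the bilinear estimate and derives the local theory from it, and Section \ref{s:main} proves Theorem \ref{main} and Corollary \ref{cor}. Section \ref{s:pre} collects estimates for free waves. The bilinear estimate is proved in Section \ref{s:multi}.

\section{Notation and Function Spaces}\label{s:not}
Unless stated otherwise, $0<m\le2M$, and constants may depend on the masses. The letters $c$ and $C$ denote small and large positive constants. We write $\lr\xi_m=(m^2+|\xi|^2)^{1/2}$ and fix $\rho\in C_0^\infty(\frac12,2)$ with $\sum_{j}\rho(2^{j}\cdot)=1$ on $(0,\infty)$. The inhomogeneous Littlewood-Paley projections are $P_\lambda$, $\lambda\ge1$, and $\lr{F,G}$ is the inner product of $L^2_{t,x}$.

Let $\Gamma=(\gamma^0\gamma^1,\gamma^0\gamma^2,\gamma^0\gamma^3)$ and $\Phi_\pm=\frac12\lr\nabla_m^{1/2}(\phi\pm i\lr\nabla_m^{-1}\partial_t\phi)$. Define the operator $\mc A$ by its symbol, which is $\Gamma\cdot\xi+M\gamma^0$ on \emph{spinor waves} $\psi\in\CC^4$ and $\mathrm{diag}(\lr\xi_m,-\lr\xi_m)$ on \emph{scalar waves} $\Phi=(\Phi_+,\Phi_-)$. Then \eqref{DKG} becomes
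\begin{equation}\label{first}
\begin{split}
(-i\partial_t+\mc A)\psi&=\gamma^0\phi\psi,\qquad\qquad \phi=\lr\nabla_m^{-\frac12}(\Phi_++\Phi_-),\\
(-i\partial_t+\mc A)\Phi&=\tfrac12\lr\nabla_m^{-\frac12}(\overline\psi\psi)\,(1,-1),
\end{split}
\end{equation}
and $\mc H$ corresponds to $u=(\psi,\Phi)\in L^2$ with $\Phi_-=\Phi_+^*$. We abbreviate \eqref{first} as $(-i\partial_t+\mc A)u=\mc N(u,u)$, with $\mc N$ real bilinear. Let $\Pi_\pm$ be the positive and negative spectral projections of $\mc A$, and
\[
\mc U(t)=e^{-it\mc A},\qquad \mc IF(t)=i\int_{-\infty}^t\mc U(t-t')F(t')\,dt'.
\]

We use the spaces of Koch and Tataru \cite{KoT}. A \emph{step function} is a finite sum $u=\sum_J\ind_J\,\mc U(t)f_J$ over disjoint intervals $J=[a,b)$, $-\infty<a<b\le\infty$. For a norm $Y$ on the data we put $\|u\|_{\ell^sY}=(\sum_J\|f_J\|_Y^s)^{1/s}$, and we omit $Y$ if $Y=L^2$. The space $U^s$ is the atomic space whose atoms are the step functions with $\|u\|_{\ell^s}\le1$. The space $V^s$ consists of the right-continuous $u$ for which $\mc U(-t)u(t)$ vanishes at $-\infty$ and has finite $s$-variation in $L^2$; this variation is the norm. We have $U^r\subset V^r\subset U^s$ for $1\le r<s<\infty$ \cite{HHK}. Directly from the definitions, for $F\in L^1_tL^2_x$,
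\begin{equation}\label{dual}
\|\mc IF\|_{V^{s'}}\le\sup\big\{|\lr{F,z}| : z\text{ a step function with bounded steps},\ \|z\|_{\ell^s}\le1\big\}.
\end{equation}
Throughout the paper
\[
p=\tfrac52,\qquad q=\tfrac95,\qquad\text{so that}\qquad p'<q<2<q'<p.
\]
Put $\|u\|_\D=\|\lr\nabla^{-1/2}u\|_{L^4_{t,x}}$. The Strichartz estimate gives $\|u\|_\D\ls\|u\|_{U^4}$. For a small $\theta>0$, to be fixed in Section \ref{s:multi}, let
\[
N(u)=\|u\|_\D^\theta\|u\|_{U^p}^{1-\theta}\ls\|u\|_{U^p}.
\]

Fix an even real $\chi\in C_0^\infty(-\frac18,\frac18)$ equal to $1$ near $0$. For dyadic $d$ and $\zeta\in[0,1]$ define
\[
C_{\le d}u(t)=\int\mc U(s/d)u(t-s/d)\check\chi(s)\,ds,\qquad C_{>d}=1-C_{\le d},\qquad u^\zeta=C_{\le d}u+\zeta C_{>d}u.
\]
If $u$ is a step function, then $u^\zeta$ is an average of step functions with the same data $f_J$. Moreover, if $Y$ is invariant under $\mc U(t)$, then
\begin{equation}\label{mod}
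\|C_{>d}u\|_{L^s_tY}\ls d^{-\frac1s}\|u\|_{\ell^sY}.
\end{equation}
Indeed, a shift in time by $h$ changes $\mc U(-t)u$ only within distance $|h|$ of the jumps.

Both nonlinearities in \eqref{first} are dual to the form
\[
\Lambda(u_0,u_1,u_2)=\int\lr\nabla_m^{-\frac12}(u_{0,+}+u_{0,-})\;\overline{u_2}u_1\,dx\,dt,
\]
where $u_0$ is a scalar wave and $u_1,u_2$ are spinor waves. The masses are $m_0=m$ and $m_1=m_2=M$, and the spatial frequencies satisfy $\xi_2=\xi_0+\xi_1$. Given signs $\pm_j$, we put
\[
E_j=\pm_j\lr{\xi_j}_{m_j},\qquad \Omega=E_0+E_1-E_2.
\]
A \emph{block} is a triple $B=(\lambda_0,\lambda_1,\lambda_2)$ of dyadic frequencies. We always write
\[
\lambda=\max_j\lambda_j,\qquad\nu=\min_j\lambda_j,\qquad R=\lambda/\nu .
\]
Only blocks whose two largest frequencies are comparable matter. A \emph{piece} $\pi$ of $B$ is a choice of the three signs and of a dyadic $d>0$. The form $\Lambda_B$ is obtained from $\Lambda$ by applying $P_{\lambda_j}$ to $u_j$. The form $\Lambda_\pi$ is obtained by also applying $\Pi_{\pm_j}$ and inserting the multiplier $\rho(|\Omega|/d)$. We call $\pi$ \emph{regular} if $d\nu\ge c_0$ and \emph{degenerate} otherwise, where $c_0$ is a small constant. A block has only finitely many nonzero regular pieces.

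Let $u_j\in L^\infty_tL^2_x$, one of them with compact support in time. By the support of $\chi$ we have $\Lambda_\pi(u_0^0,u_1^0,u_2^0)=0$. Differentiating in $\zeta$ gives $\Lambda_\pi=\sum_{k=0}^2\Lambda_\pi^k$, where
\[
\Lambda_\pi^2=\int_0^1\Lambda_\pi(u_0^\zeta,u_1^\zeta,C_{>d}u_2)\,d\zeta,
\]
and similarly for $k=0,1$. Hence
\begin{equation}\label{split}
\Lambda_B=\Lambda_B^0+\Lambda_B^1+\Lambda_B^2+\Lambda_B^{\deg},
\end{equation}
where $\Lambda_B^k$ is the sum of $\Lambda_\pi^k$ over the regular pieces, and $\Lambda^{\deg}_B$ is the sum of $\Lambda_\pi$ over the degenerate pieces. We write $\Lambda_B^k(u;v,w)$, with the wave in slot $k$ listed first. Complex conjugation interchanges slots $1$ and $2$ and replaces $u_0$ by $\iota u_0=(u_{0,-}^*,u_{0,+}^*)$. The map $\iota$ commutes with $\mc U(t)$. Thus every estimate for $k=2$ also holds for $k=1$.

For a scalar wave $u$ take $k=0$, and for a spinor wave take $k=2$. Let $\|u\|_\Z$ be the best constant in
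\begin{equation}\label{Z}
\sum_B|\Lambda_B^k(u;v,w)|\le\|u\|_\Z\,N(v)N(w),
\end{equation}
where $v,w\in U^p$ have compact support in time. Finally, put
\[
\|u\|_\X=\|u\|_{V^{q'}}+\|u\|_\Z .
\]
For a bounded interval $I=[a,b)$, let $\X(I)$ be the space of $u$ with $\|u\|_\X<\infty$ which vanish outside $I$. Each term in \eqref{Z} is continuous in $P_{\lambda_k}u\in L^\infty_tL^2_x$. So the norm is lower semicontinuous, and $\X(I)$ is complete. Note that
\[
N(u)\ls\|u\|_\D^\theta\|u\|_\X^{1-\theta}\ls\|u\|_\X.
\]

\section{Local theory in the charge class}\label{s:loc}
The following estimate is proved in Section \ref{s:multi}. Its constants do not depend on $I$.

\begin{theorem}\label{bil}
There is $\theta>0$ such that $\|u\|_\X\ls\|u\|_{U^q}$ and the following holds. Let $F(v,w)$ be either $\gamma^0\phi\psi$ with $(v,w)=(\Phi,\psi)$, or $\frac12\lr\nabla_m^{-1/2}(\overline\varphi\psi)(1,-1)$ with $(v,w)=(\psi,\varphi)$. Then, for $v,w\in\X(I)$,
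\begin{equation}\label{bilest}
\|\ind_I\mc IF(v,w)\|_\X\ls\|v\|_\X N(w)+N(v)\|w\|_\X.
\end{equation}
\end{theorem}

Since $V^1\subset U^q$, the first assertion implies
\begin{equation}\label{lin}
\|\ind_I\,\mc U(t)f\|_\X\ls\|f\|_{L^2},\qquad\|\ind_I\mc I(\ind_IG)\|_\X\ls\|G\|_{L^1(I;L^2)}.
\end{equation}

\begin{theorem}[Local well-posedness]\label{lwp}
There are $\epsilon_0,C_0>0$ with the following property. Let $I=[a,b)$ be bounded, and let $g$ be a Schwartz function with
\[
(1+\|g\|_{L^2})\|\mc U(t)g\|_{L^1(I;L^\infty)}\le\epsilon_0.
\]
If $\|f-\mc U(a)g\|_{L^2}<\epsilon_0$, then there is a unique $\mc H$-solution $u$ on $I$ with $u(a)=f$. It satisfies $\|\ind_Iu\|_\X\le C_0(1+\|f\|_{L^2})$, and the map $f\mapsto\ind_Iu\in\X(I)$ is Lipschitz with constant $C_0$.
\end{theorem}

\begin{proof}
Write $\ind_Iu=u_g+z$ with $u_g=\ind_I\mc U(t)g$. We have to solve
\[
z=\ind_I\,\mc U(t-a)(f-\mc U(a)g)+\ind_I\mc I\big(\mc N(u_g,u_g)+\mc N(u_g,z)+\mc N(z,u_g)+\mc N(z,z)\big).
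\]
The operator $\lr\nabla_m^{-1/2}$ is bounded on $L^2$ and on $L^\infty$. So the three terms containing $u_g$ have $L^1_tL^2_x$ norm $\ls\epsilon_0(1+\|z\|_\X)$. By \eqref{bilest} and \eqref{lin}, the right hand side is a contraction on a fixed small ball of $\X(I)$ if $\epsilon_0$ is small. The fixed point has norm $O(\epsilon_0)$, and it is a Lipschitz and smooth function of $f$.

If $f\in H^n$ for an integer $n$, then $h\mapsto f(\cdot+h)$ is $C^n$ into $L^2$. By translation invariance, $h\mapsto u(t,\cdot+h)$ is $C^n$ into $L^\infty(I;L^2)$ near $h=0$. Hence $u\in L^\infty(I;H^n)$. So smooth data give classical solutions, and in general $u$ is an $\mc H$-solution by the Lipschitz bound. Uniqueness follows from the same bound and the uniqueness of classical solutions.
\end{proof}

By density, Theorem \ref{lwp} applies on all sufficiently short intervals, uniformly for data in a compact subset of $L^2$.

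\begin{theorem}\label{apriori}
For every $A\ge1$ there are $\delta,C_A>0$ such that the following holds. If $u=(\psi,\Phi)$ is an $\mc H$-solution on $[t_0,t_1)$, $t_1\le\infty$, with $\|u(t_0)\|_{L^2}\le A$ and $\|\ind_{[t_0,t_1)}\psi\|_\D\le\delta$, then $\|\ind_{[t_0,T)}u\|_\X\le C_A$ for all $T<t_1$.
\end{theorem}

\begin{proof}
Let $\Phi_L=\mc U(t-t_0)\Phi(t_0)$ and $0<\epsilon<1$. Divide $[t_0,\infty)$ into $n\ls(A/\epsilon)^4$ intervals $J_l$ with $\|\ind_{J_l}\Phi_L\|_\D\le\epsilon$. Put $I_l=J_l\cap[t_0,T)$ and $\mu(T)=\max_l\|\ind_{I_l}\psi\|_\X$. By Theorem \ref{lwp} and the triangle inequality, $\ind_{I_l}u\in\X(I_l)$.

Suppose that $\mu(T)\le KA$. Apply \eqref{bilest} to the scalar equation on each $I_l$, and add up the contributions using \eqref{lin}. This gives
\[
\|\ind_{I_l}(\Phi-\Phi_L)\|_\X\le Cn\delta^\theta(KA)^{2-\theta}\le\epsilon
\]
if $\delta$ is small in terms of $\epsilon,K,A$. Thus $\|\ind_{I_l}\Phi\|_\X\ls A$ and $\|\ind_{I_l}\Phi\|_\D\ls\epsilon$. By conservation of charge, $\|u(t)\|_{L^2}\le3A$ on $[t_0,T]$, and the Dirac equation gives
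\[
\|\ind_{I_l}\psi\|_\X\ls A+A\delta^\theta(KA)^{1-\theta}+\epsilon^\theta A^{1-\theta}KA.
\]
Choose $\epsilon$ and then $\delta$ small. We obtain $\mu(T)\le C_1A$, with $C_1$ independent of $K$.

By Theorem \ref{lwp}, we then have $\mu(T')\le C_1A+5C_0A$ for $T\le T'\le T+\eta$, where $\eta>0$ is uniform on compact subsets of $[t_0,t_1)$. With $K=C_1+5C_0$, induction gives $\mu(T)\le C_1A$ for all $T<t_1$. It remains to sum over $l$.
\end{proof}

\begin{remark}\label{masses}
For arbitrary $M,m\ge0$, define $\mc A$, $\Phi$ and $\X$ using the masses $(1,1)$. Then \eqref{first} acquires an additional linear term which is bounded on $L^2$. By \eqref{lin}, its contribution is $O(|I|\,\|u\|_{L^\infty_tL^2_x})$. So both proofs apply, provided that $|I|(1+\|g\|_{L^2})\le\epsilon_0$ in Theorem \ref{lwp} and $t_1-t_0\le\delta$ in Theorem \ref{apriori}.
\end{remark}

\begin{remark}\label{sharp}
The range $m\le2M$ is optimal for \eqref{bilest}. If $m>2M$, choose $\xi_*\neq0$ with $2\lr{\xi_*}_M=m$. Then $\Pi_-(\xi_*)\gamma^0\Pi_+(\xi_*)\ne0$. Take free spinor waves $\psi,\varphi$ of opposite signs and unit charge, whose data have nearly constant Fourier transforms on an $\epsilon^2\times\epsilon\times\epsilon$ box centred at $\xi_*$, with the short side parallel to $\xi_*$. Then $\Omega=O(\epsilon^2)$ for one sign of the output. For suitable polarisations, the Duhamel term on $I=[0,c\epsilon^{-2})$ therefore reaches size $\approx1$ in $L^2$. However, $\|\ind_I\psi\|_\D+\|\ind_I\varphi\|_\D\ls\epsilon^{1/2}$.
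\end{remark}

\section{Proofs of the main results}\label{s:main}
\subsection{Proof of Theorem \ref{main}}
Part (i) follows from Theorem \ref{lwp}, Remark \ref{masses} and time reversal.

Assume \eqref{cond}. By conservation of charge, there are $A\ge1$ and times $t_0$ arbitrarily close to $T_+$ with $\|u(t_0)\|_{L^2}\le A$. For such $t_0$ close enough to $T_+$, Theorem \ref{apriori} applies on $[t_0,T_+)$. This holds for $0<m\le2M$, and by Remark \ref{masses} it holds for all masses if $T_+<\infty$. Then $\mc U(-t)u(t)$ has finite $q'$-variation on $[t_0,T_+)$, so it converges in $L^2$ as $t\to T_+$. If $T_+<\infty$, Theorem \ref{lwp} extends the solution, which is a contradiction. This proves (ii) and one implication of (iii).

Conversely, suppose that $\mc U(-t)u(t)\to u_+$ as $t\to\infty$. Choose a Schwartz function $g$ with $\|g-u_+\|_{L^2}<\epsilon_0/2$. Since $\|\mc U(t)g\|_{L^\infty}\ls_g\lr t^{-3/2}$, there is $T$ such that Theorem \ref{lwp} applies on $[T,b)$ for every $b>T$. Covering $[0,T]$ by finitely many short intervals, we obtain \eqref{cond}.

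\subsection{Proof of Corollary \ref{cor}}
Let $u$ scatter and have datum $f$. As just shown, it is constructed on $[0,\infty)$ by finitely many applications of Theorem \ref{lwp}, and likewise on $(-\infty,0]$. So every $\tilde f$ near $f$ has a global solution $\tilde u$ which scatters, and
\[
\sup_t\|\tilde u(t)-u(t)\|_{L^2}\le C_f\|\tilde f-f\|_{L^2}.
\]
Data with $\psi(0)=0$ give free solutions. For the last claim, take $\tilde f=f(\cdot+h)$ and use
\[
\|f\|_{H^s}^2\approx\|f\|_{L^2}^2+\int_{|h|\le h_0}\|f(\cdot+h)-f\|_{L^2}^2|h|^{-3-2s}\,dh.
\]
Continuity and scattering in $H^s$ follow by dominated convergence.

\section{Geometry and estimates for free waves}\label{s:pre}
Let $\vv_j=\xi_j/E_j$ be the velocities, and $V_j=(\vv_j,m_j/|E_j|)\in\mathbb S^3$. Put $\pp_0=(E_0,\xi_0)$, $\pp_1=(E_1,\xi_1)$ and $\pp_2=-(E_2,\xi_2)$, so that $\pp_0+\pp_1+\pp_2=(\Omega,0)$. For $\{i,j,k\}=\{0,1,2\}$, and with the Minkowski product,
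\[
K_k:=(\pp_i+\pp_j)^2-m_k^2=\Omega(\Omega-2\pp_k^0)=m_i^2+m_j^2-m_k^2+2\,\pp_i\cdot\pp_j,
\]
\[
|\pp_i\cdot\pp_j|=|E_iE_j|(1-\vv_i\cdot\vv_j)=m_im_j+\tfrac12|E_iE_j||V_i-V_j|^2.
\]
The condition $m\le2M$ means that $|m_i^2+m_j^2-m_k^2|\le2m_im_j$. Consequently
\begin{equation}\label{res}
1+|K_k|\approx\lambda_i\lambda_j\big(|\vv_i-\vv_j|^2+\lambda_i^{-2}+\lambda_j^{-2}\big),\qquad|K_k|\ge|E_iE_j||V_i-V_j|^2.
\end{equation}
If $m<2M$, then $|K_k|\gtrsim1$, and no degenerate pieces occur.

For a regular piece we fix a dyadic $\beta\approx(d/\nu)^{1/2}$ if $d\ll\nu$, and $\beta=1$ otherwise. We put $\alpha=\beta/R$ if $\lambda_0\ll\lambda$ and $d\ls\nu$, and $\alpha=\beta$ otherwise.

\begin{lemma}\label{geo}
Let $\Lambda_\pi\neq0$. Then $d\ls\nu$ or $d\approx\lambda$. If $\pi$ is degenerate, then $R\ls1$. If $\pi$ is regular, then on the support of its symbol
\[
|\vv_i-\vv_j|+\nu^{-1}\ls\beta,\qquad|\vv_1-\vv_2|+\lambda_1^{-1}+\lambda_2^{-1}\ls\alpha.
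\]
If in addition $\beta<1$ and $\nu\beta\gg R$, then $|\vv_i-\vv_j|\gtrsim\beta/R$ for $i\ne j$.
\end{lemma}

\begin{proof}
The two largest $|E_j|$ differ by $O(\nu)$, which gives the first claim. Apply \eqref{res} to the pairs which contain the lowest frequency. This gives
\[
\nu\lambda\big(|\vv_i-\vv_j|^2+\nu^{-2}\big)\ls1+d\lambda.
\]
For degenerate pieces we get $R\ls1+c_0R$, and for regular pieces we get the first bound. If $\lambda_0\ll\lambda$ and $d\ls\nu$, then $1+|K_0|\ls d\nu$, which gives the second bound. If $\beta<1$, then $|K_k|\gtrsim d\nu$ for all $k$, which gives the last claim.
\end{proof}

For $\omega\in\mathbb S^2$ let $\Pi_\omega=\frac12(1+\Gamma\cdot\omega)$. Then $\Pi_\omega+\Pi_{-\omega}=1$ and $\gamma^0\Pi_\omega=\Pi_{-\omega}\gamma^0$. On spinors, $\Pi_\pm(\xi)=\frac12(1+\Gamma\cdot\vv+M\gamma^0/E)$ and $\Pi_\pm\Gamma\Pi_\pm=\vv\Pi_\pm$. Hence
\begin{equation}\label{proj}
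|\Pi_\pm(\xi)-\Pi_\omega|+|\Pi_{-\omega}\Pi_\pm(\xi)|\ls(1-\vv\cdot\omega)^{\frac12}\approx|\vv-\omega|+\lr\xi^{-1}.
\end{equation}
We use the null structure of \cite{DFS} through the identity
\begin{equation}\label{null}
\Pi_{\pm_2}\gamma^0\Pi_{\pm_1}=(\Pi_{\pm_2}-\Pi_\omega)\gamma^0\Pi_{\pm_1}+\Pi_\omega\gamma^0(\Pi_{\pm_1}-\Pi_\omega).
\end{equation}
By Lemma \ref{geo}, the symbol of a regular piece is $O(n_\pi)$, where
\begin{equation}\label{size}
n_\pi:=\alpha\lambda_0^{-\frac12}\ls\Big(\frac d{\nu\lambda}\Big)^{\frac12}.
\end{equation}
This bound improves by the factor $R^{-1/2}$ if $\lambda_0\ll\lambda$ and $d\ls\nu$, and also if $\lambda_0\approx d\approx\lambda$.

In the rest of this section all free waves have a fixed sign. The next two lemmas are estimates of null frame type, compare \cite{Ta}.

\begin{lemma}\label{line}
Let $\omega\in\mathbb S^2$ and $h(\xi)=E(\xi)-\xi\cdot\omega$. Then
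\[
\|(\mc U(t)f)(y+t\omega)\|_{L^4_yL^2_t}\ls\big\||h|^{-\frac14}\lr\xi^{\frac12}\widehat f\,\big\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $\xi=(\xi_\parallel,\xi_\perp)$, with $\xi_\parallel=\xi\cdot\omega$, and let $m_*$ be the mass. The level sets of $h$ are the paraboloids $\xi_\parallel=(m_*^2+|\xi_\perp|^2-h^2)/(2h)$, and $d\xi=|E/h|\,dh\,d\xi_\perp$. The phase of the wave is $y\cdot\xi-th$. Apply Plancherel's theorem in $t$ and Minkowski's inequality. Then, for fixed $h$, apply the $L^4$ Strichartz estimate for the Schr\"odinger equation on $\RR^2$, with time variable $y\cdot\omega$. The square of the left hand side is thus bounded by
\[
\iint|h|^{\frac12}|E/h|^2|\widehat f|^2\,d\xi_\perp dh=\int|h|^{-\frac12}|E||\widehat f|^2\,d\xi.\qedhere
\]
\end{proof}

Suppose that $\widehat f$ is supported in a cube of side $\nu$ at frequency $\lambda_i\ge\nu$. After cutting the cube into $O(1)$ parts, we can choose $\omega$ such that $|h|\approx\lambda_i$. Bernstein's inequality in $t$ then gives the known estimate \cite{KT,BH}
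\begin{equation}\label{cube}
\|\mc U(t)f\|_{L^4_{t,x}}\ls(\nu\lambda_i)^{\frac14}\|f\|_{L^2}.
\end{equation}
Let $T$ be a bilinear multiplier in $x$ with symbol bounded by $1$, whose input frequencies $\lambda_i,\lambda_j$ and output frequency form a block. On the Fourier side, $T$ applied to free waves is dominated by the product of the free waves with Fourier data $|\widehat f|$ and $|\widehat g|$. Decomposing into cubes of side $\nu$, we obtain from \eqref{cube}
\begin{equation}\label{prod}
\|T(\mc Uf,\mc Ug)\|_{L^2_{t,x}}\ls\nu^{\frac12}(\lambda_i\lambda_j)^{\frac14}\|f\|_{L^2}\|g\|_{L^2}.
\end{equation}

For dyadic $\beta<1$ let $\mc C_\beta$ be a finitely overlapping cover of $\mathbb S^2$ by caps of radius $\beta$, with an adapted smooth partition of unity. Let $\mc C_1=\{\mathbb S^2\}$. For $f$ of sign $\pm$, we denote by $f_\kappa$ the localisation to $\pm\xi/|\xi|\in\kappa$, and we put
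\[
f^\circ(\omega)=\|\widehat f(\pm\varrho\omega)\|_{L^2(\varrho^2d\varrho)},\qquad\|f\|_{L^r_\kappa}=\beta^{1-\frac2r}\|f^\circ\|_{L^r(\kappa)}\quad(\kappa\in\mc C_\beta).
\]

\begin{lemma}\label{trans}
Let $T$ be as above, with symbol supported where $|\vv_i-\vv_j|\ge\ell$, and let $\ell\gg\lambda_i^{-1}$. Then
\[
\|T(\mc Uf,\mc Ug)\|_{L^2_{t,x}}\ls\ell^{-1}\lambda_i\|f^\circ\|_{L^1(\mathbb S^2)}\|g\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Conjugating a wave does not change its velocity, so we may assume that the frequencies add. Write $\xi_i=\pm_i\varrho\omega$, and use Minkowski's inequality in $\omega$. For fixed $\omega$, the map $(\varrho,\xi_j)\mapsto(E_i+E_j,\xi_i+\xi_j)$ is at most two-to-one almost everywhere, since $\varrho$ solves a quadratic equation. Its Jacobian is
\[
|\omega\cdot(\vv_i-\vv_j)|=|(1-\omega\cdot\vv_j)-(1-|\vv_i|)|\gtrsim\ell^2.
\]
By Plancherel's theorem, the direction $\omega$ contributes $O(\ell^{-1}\lambda_if^\circ(\omega)\|g\|_{L^2})$.
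\end{proof}

The next lemma is a variant of the summation inequalities in \cite{BV}.

\begin{lemma}\label{sum}
If $1\le r<2<s<\infty$, then
\[
\sum_\beta\Big(\sum_{\kappa\in\mc C_\beta}\|f\|_{L^r_\kappa}^s\Big)^{\frac2s}\ls\|f\|_{L^2}^2.
\]
In particular, $\sum_\beta\sum_{\kappa\in\mc C_\beta}\|f\|_{L^r_\kappa}^s\ls\|f\|_{L^2}^s$.
\end{lemma}

\begin{proof}
The $\ell^s(\mc C_\beta)$ norm is bounded both by $\beta^{1-2/r}\|f^\circ\|_{L^r}$ and by $\beta^{1-2/s}\|f^\circ\|_{L^s}$. So it is bounded by $t^{-\vartheta}K(t,f^\circ;L^r,L^s)$, where $K$ is the $K$-functional, $t=\beta^{2/r-2/s}$ and $\frac12=\frac{1-\vartheta}r+\frac\vartheta s$. Now use $(L^r,L^s)_{\vartheta,2}=L^2$, see \cite{BL}.
\end{proof}

Finally, we estimate a product near a null hyperplane in Fourier space. This is the source of the gain in the second iterate.

\begin{lemma}\label{slab}
Let $\Phi,\psi$ be free waves of unit $L^2$ norm and of frequencies $\lambda_0,\lambda_1$. For every bounded interval $J$, every $\omega\in\mathbb S^2$ and every $\delta>0$,
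\[
\big\|\mc F_{t,x}(\ind_J\,\phi\,\Pi_{-\omega}\psi)\big\|_{L^2(|\tau+\xi\cdot\omega|\le\delta)}\ls\delta^{\frac12}\Big(1+\frac{\lambda_0}{\lambda_1}\Big)^{\frac12}.
\]
\end{lemma}

\begin{proof}
Let $h_j=E_j-\xi_j\cdot\omega=E_j(1-\vv_j\cdot\omega)$. Decompose the data into parts $f_{L_0},g_{L_1}$ with $|h_j|\approx L_j$ dyadic. By \eqref{proj}, $\Pi_{-\omega}$ contributes the factor $(L_1/\lambda_1)^{1/2}$.

For the sum of all terms with $L_1\ls\delta$, the $L^4_{t,x}$ Strichartz estimate gives the bound $\delta^{1/2}$. Let $L_1\gg\delta$ from now on.

If $L_1\ls L_0$, we use the coordinates $y=x-t\omega$. The left hand side is bounded by $\delta^{1/2}$ times the $L^2_yL^1_t$ norm of the product. By Lemma \ref{line}, this is
\[
\ls\delta^{\frac12}(L_1/L_0)^{\frac14}\|f_{L_0}\|_{L^2}\|g_{L_1}\|_{L^2}.
\]

If $L_1\gg L_0$, then $|\tau+E_0+E_1|=|\tau+\xi\cdot\omega+h_0+h_1|\approx L_1$, so $|\widehat{\ind_J}(\tau+E_0+E_1)|\ls L_1^{-1}$. The support of $\widehat f_{L_0}$ has measure $\ls\lambda_0^2L_0$. Young's inequality gives the bound
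\[
\delta^{\frac12}L_1^{-1}\Big(\frac{L_1}{\lambda_0\lambda_1}\Big)^{\frac12}\lambda_0L_0^{\frac12}\|f_{L_0}\|_{L^2}\|g_{L_1}\|_{L^2}=\delta^{\frac12}\Big(\frac{\lambda_0L_0}{\lambda_1L_1}\Big)^{\frac12}\|f_{L_0}\|_{L^2}\|g_{L_1}\|_{L^2}.
\]
Both bounds are summable in $L_0,L_1$ by Schur's test.
\end{proof}

\section{Multilinear Estimates}\label{s:multi}
Fix an output slot $k\in\{0,2\}$, and let $i,j$ be the input slots. Define the bilinear multiplier $T_\pi$ by $\Lambda_\pi=\lr{T_\pi(v,w),u}$, where slot $k$ contains $u$ if $k=2$ and $\iota u$ if $k=0$. Then $\Lambda_B^k=\lr{O_B(v,w),u}$, where
\[
O_B(v,w)=\sum_{\pi\text{ regular}}C_{>d}\widetilde T_\pi(v,w),\qquad\widetilde T_\pi(v,w)=\int_0^1T_\pi(v^\zeta,w^\zeta)\,d\zeta.
\]
Let $F_B$ be the frequency localised nonlinearity. By \eqref{split},
\begin{equation}\label{FB}
F_B=O_B+F_B^\flat,
\end{equation}
where $F_B^\flat$ is dual to $\Lambda_B^i+\Lambda_B^j+\Lambda_B^{\deg}$. For $k=0$ we suppress the constant matrix $\frac12\mathrm{diag}(1,-1)$. It plays no role, since the two signs of a scalar wave are estimated separately.

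From now on a block also fixes the signs of the two inputs, but \emph{not} the sign of the output. In estimates for a single block, each wave is assumed to have the frequency of its slot. We call $B$ \emph{critical} if $k=2$, $\lambda_2\ll\lambda$ and $\pm_0=-\pm_1$. We put $G_B=1$ if $B$ is critical, and $G_B=R^{-c}$ otherwise.

A \emph{cell} $\cc$ is a regular piece together with a cap $\kappa_l\in\mc C_\beta$ for each slot $l$. We write $T_\cc$ and $\Lambda^k_\cc$ for the corresponding localisations. By Lemma \ref{geo}, the three caps lie within distance $O(\beta)$ of each other. Hence each cap occurs in $O(1)$ cells of a given block.

We shall use two general devices. First, once the steps are fixed, our operators are multilinear in the data $(f_J)$. So multilinear complex interpolation \cite[Theorem 4.4.1]{BL} applies to the mixed norms $\ell^sL^r_\kappa$. Second, suppose that we have bounds for atoms in terms of numbers $A_\cc(v)$ which are summable in $\ell^s$ over $\cc$. For $v=\sum_a c_av^a$ the same bounds hold with $A_\cc(v)=\sum_a|c_a|A_\cc(v^a)$. We may then take geometric means with bounds that involve $\|v\|_\D$.

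\subsection{The bilinear estimate}
\begin{lemma}\label{cell}
Let $\mc E_\cc=d^{-1/2}\sup_\zeta\|T_\cc(v^\zeta,w^\zeta)\|_{L^2_{t,x}}$. For step functions $v,w$ we have
\begin{align}
\mc E_\cc&\ls G_B\|v_{\kappa_i}\|_{\ell^{7/2}}\|w_{\kappa_j}\|_{\ell^{7/2}},\label{e1}\\
\mc E_\cc&\ls R^C\|v\|_{\ell^2L^{4/3}_{\kappa_i}}\|w\|_{\ell^2L^{4/3}_{\kappa_j}}\qquad\text{if }\beta<1\text{ and }\nu\beta\gg R.\label{e2}
\end{align}
For arbitrary $v,w$ we have
\begin{equation}\label{e3}
\mc E_\cc\ls R^C\|v\|_\D\|w\|_\D.
\end{equation}
\end{lemma}

\begin{proof}
By averaging, we may drop the superscript $\zeta$ in \eqref{e1} and \eqref{e2}. Since $T_\cc$ acts at fixed time, any $L^2_{t,x}$ bound for free waves extends to step functions with $\ell^2$ norms.

\emph{Proof of \eqref{e1}.} Split all three waves into cubes of side $\nu$. If $\alpha<\beta$, split the two spinors further into caps of radius $\alpha$. The cubes of the two highest frequencies determine each other up to $O(1)$ choices, and so do the caps of the two spinors. Next write $\rho(|\Omega|/d)$ as a superposition of the functions $e^{is\Omega/d}$, with a Schwartz weight. These only change the data by unitary multipliers. If $\alpha<1$, expand the null form by \eqref{null}, with $\omega$ the centre of the cap.

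By duality and the Cauchy-Schwarz inequality, $\|T_\cc(v,w)(t)\|_{L^2_x}$ is now bounded by an average of terms $n_\pi\|Sv\,Sw\|_{L^2_x}$. Here $Sv$ is the square function of the parts of $v_{\kappa_i}$, each modified by a bounded Fourier multiplier. On each step, \eqref{cube} and Minkowski's inequality apply. Hence $\|Sv\|_{L^4_{t,x}}\ls(\nu\lambda_i)^{1/4}\|v_{\kappa_i}\|_{\ell^4}$, and
\[
\mc E_\cc\ls d^{-\frac12}n_\pi\nu^{\frac12}(\lambda_i\lambda_j)^{\frac14}\|v_{\kappa_i}\|_{\ell^4}\|w_{\kappa_j}\|_{\ell^4}.
\]
By \eqref{size}, the constant is $O(R^{-1/4})$ if $\lambda_k\approx\lambda$, and $O(1)$ if $\lambda_k\ll\lambda$.

Suppose that $\lambda_k\ll\lambda$ and $B$ is not critical. The improvement of \eqref{size} gives the constant $R^{-1/2}$, except when $k=0$ and $d\approx\lambda$. In that case $|\vv_1-\vv_2|\approx1$ by \eqref{res}. A cube of side $\nu$ lies in a cap of radius $O(1/R)$. So Lemma \ref{trans}, applied on pairs of cubes, gives the constant $d^{-1/2}n_\pi\nu\ls R^{-1/2}$ with $\ell^2$ norms. Interpolating with the $\ell^4$ bound proves \eqref{e1}.

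\emph{Proof of \eqref{e2}.} Lemmas \ref{geo} and \ref{trans} give the constant $d^{-1/2}n_\pi R\lambda\ls R^C$ with the norms $L^1_{\kappa_i}\times L^2_{\kappa_j}$. The same holds with the roles of $v,w$ reversed. Now interpolate.

\emph{Proof of \eqref{e3}.} Remove $\rho(|\Omega|/d)$ as above, and use \eqref{null} with $\omega$ the centre of $\kappa_1$. This gains the factor $\beta$. Suppose first that $\beta<1$, and let $l$ be an input slot. Use the coordinates $\xi=\pm\lambda_l(\eta_1\omega+\beta\eta')$ with $\eta'\perp\omega$. Since $\lambda_l\beta\gtrsim1$, the functions
\[
\beta^{-1}(\Pi_\pm(\xi)-\Pi_\omega)\qquad\text{and}\qquad(\lambda_l\beta^2)^{-1}(E(\xi)-\xi\cdot\omega)
\]
have bounded derivatives of all orders in $\eta$ on the support of the cut-off. Also $\lambda_l\beta^2\ls Rd$. Therefore all multipliers acting on $v$ and $w$, including the propagators $\mc U(s/d)$ in the definition of $v^\zeta$, have kernels of $L^1$ norm $\ls(R\lr s)^C$. For $\beta=1$ the same holds with $\xi=\lambda_l\eta$. H\"older's inequality gives \eqref{e3}, because $\beta\lambda_0^{-1/2}(\lambda_i\lambda_j)^{1/2}\ls R^Cd^{1/2}$.
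\end{proof}

\begin{proposition}\label{L2}
Let $\mc E_B=(\sum_\pi d^{-1}\|\widetilde T_\pi(v,w)\|_{L^2_{t,x}}^2)^{1/2}$, with the sum over the regular pieces of $B$. For every $\eta>0$,
\begin{align*}
\mc E_B&\ls_\eta G_BR^\eta\|v\|_{U^3}\|w\|_{U^3},\\
\mc E_B&\ls R^C\big(\|v\|_\D\|w\|_\D\big)^{\frac14}\big(\|v\|_{U^3}\|w\|_{U^3}\big)^{\frac34}.
\end{align*}
\end{proposition}

\begin{proof}
Where \eqref{e2} holds, interpolate it with \eqref{e1}, giving it a small weight. For some $r<2$ we get
\[
\mc E_\cc\ls G_BR^{\eta/2}A_\cc(v)A_\cc(w),\qquad A_\cc(v)=\|v\|_{\ell^3L^r_{\kappa_i}}.
\]
Only $O(\log2R)$ values of $\beta$ remain, and for these we use \eqref{e1}, with $r=2$. By Lemma \ref{sum}, $\sum_\cc A_\cc(v)^3\ls\log(2R)\|v\|_{U^3}^3$. By orthogonality of the output caps, $\mc E_B^2\ls\sum_\cc\mc E_\cc^2$. This gives the first bound. For the second, use \eqref{e3} for $\mc E_\cc^{1/4}$ and the bound above for $\mc E_\cc^{3/4}$.
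\end{proof}

\subsection{The trilinear estimate}
\begin{proposition}\label{tri}
If $\theta$ is sufficiently small, then
\begin{align}
|\Lambda_B^k(u;v,w)|&\ls R^{-c}\|u\|_{U^q}N(v)N(w),\label{T}\\
|\Lambda_B^{\deg}(u_0,u_1,u_2)|&\ls\sum_{\{i,j,k\}=\{0,1,2\}}\|u_k\|_{U^p}N(u_i)N(u_j).\label{Dg}
\end{align}
\end{proposition}

\begin{proof}
In a cell, the lowest frequency ranges over a set of measure $\ls\nu^3\beta^2\ls\nu^2d$. Also $\|\widehat f_\kappa\|_{L^{3/2}}\ls\lambda^{1/2}\beta^{1/3}\|f\|_{L^{3/2}_\kappa}$. So \eqref{size} and Young's inequality give two bounds at fixed time,
\begin{align*}
|\lr{T_\cc(f,g),h}_{L^2_x}|&\ls dR^{-\frac12}\|f\|_{L^2_{\kappa_i}}\|g\|_{L^2_{\kappa_j}}\|h\|_{L^2_{\kappa_k}},\\
|\lr{T_\cc(f,g),h}_{L^2_x}|&\ls dR\,\|f\|_{L^{3/2}_{\kappa_i}}\|g\|_{L^{3/2}_{\kappa_j}}\|h\|_{L^{3/2}_{\kappa_k}}.
\end{align*}
By interpolation, for some $r_0<2$,
\begin{equation}\label{fixed}
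|\lr{T_\cc(f,g),h}_{L^2_x}|\ls dR^{-\frac14}\|f\|_{L^{r_0}_{\kappa_i}}\|g\|_{L^{r_0}_{\kappa_j}}\|h\|_{L^{r_0}_{\kappa_k}}.
\end{equation}
This uses only the size and the support of the symbol.

By \eqref{fixed} and \eqref{mod} with $s=1$, the form $\Lambda_\cc^k$ has norm $\ls R^{-1/4}$ on $\ell^1L^{r_0}_\kappa\times\ell^\infty L^{r_0}_\kappa\times\ell^\infty L^{r_0}_\kappa$. By \eqref{e1} and \eqref{mod} with $s=2$, it has norm $\ls1$ on $\ell^2L^2_\kappa\times\ell^{7/2}L^2_\kappa\times\ell^{7/2}L^2_\kappa$. Since $q<2$, interpolation gives, for some $r<2$,
\[
|\Lambda_\cc^k(u;v,w)|\ls R^{-c}\|u\|_{\ell^qL^r_{\kappa_k}}\|v\|_{\ell^pL^r_{\kappa_i}}\|w\|_{\ell^pL^r_{\kappa_j}}.
\]
Each of the three factors is in $\ell^p$ with respect to $\cc$, by Lemma \ref{sum} and Minkowski's inequality. On the other hand, \eqref{e3} gives $|\Lambda_\cc^k|\ls R^C\|u\|_{U^q}\|v\|_\D\|w\|_\D$. Take the geometric mean with weights $1-\theta$ and $\theta$. As $3(1-\theta)\ge p$, we can sum over $\cc$, and \eqref{T} follows.

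Now let $\pi$ be degenerate, so that $m=2M$, $R\approx1$ and $\sigma:=(d\lambda)^{1/2}\ll1$. Since $|K_l|\ls\sigma^2$, the three vectors $V_l$ are within $O(\sigma/\lambda)$ of each other, by \eqref{res}. Moreover $K_0=-2M^2+2\pp_1\cdot\pp_2$ is small, which forces $\pm_1=-\pm_2$. The symbol of $\Pi_\pm$ is an affine function $\Pi_\pm[V]$ of $V$, and $\Pi_\mp[V]\gamma^0\Pi_\pm[V]=0$ for $V\in\mathbb S^3$.

We form cells $\cc$ with caps of radius $\approx1/\lambda$, and repeat the proof of \eqref{e1} with sets of diameter $\sigma/\lambda$ in $V$ in place of the cubes. The null form now gains $\sigma/\lambda$. In place of \eqref{cube} we use the Klein-Gordon Strichartz estimate \cite{MNO}
\[
\|\mc U(t)P_\lambda f\|_{L^{8/3}_tL^4_x}\ls\lambda^{\frac58}\|f\|_{L^2}.
\]
Since $p\le\frac83$ and $\sigma\lambda^{-3/2}\lambda^{5/4}=\sigma^{1/2}d^{1/4}$, this yields
\[
\|T_\cc(v^\zeta,w^\zeta)\|_{L^{4/3}_tL^2_x}\ls\sigma^{\frac12}d^{\frac14}\|v_{\kappa_i}\|_{U^p}\|w_{\kappa_j}\|_{U^p}.
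\]
The proof of \eqref{e3}, with $\beta\approx1/\lambda$, gives $\|T_\cc(v^\zeta,w^\zeta)\|_{L^2_{t,x}}\ls\sigma^{-C}d^{1/2}\|v\|_\D\|w\|_\D$. Combine these two bounds by H\"older's inequality, with weights $1-\theta$ and $\theta$, and apply \eqref{mod} with $s=4/(1+\theta)$. For small $\theta$ we obtain
\[
|\Lambda_\cc^k(u;v,w)|\ls\sigma^{\frac14}\|u_{\kappa_k}\|_{U^p}\big(\|v\|_\D\|w\|_\D\big)^\theta\big(\|v_{\kappa_i}\|_{U^p}\|w_{\kappa_j}\|_{U^p}\big)^{1-\theta}.
\]
We have $\sum_\kappa\|u_\kappa\|_{U^p}^p\ls\|u\|_{U^p}^p$. So we can sum over the caps and then over $\sigma$, which proves \eqref{Dg}.
\end{proof}

\subsection{The quadrilinear estimate}
Let $B,B'$ be blocks with the same output slot and comparable output frequencies. Quantities attached to $B'$ carry a prime. For inputs with compact support in time, put
\[
\mc Q=\lr{O_B(v,w),\mc IO_{B'}(v',w')}.
\]

\begin{proposition}\label{quart}
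If $\theta$ is sufficiently small, then $|\mc Q|\ls(RR')^{-c}N(v)N(w)N(v')N(w')$.
\end{proposition}

\begin{proof}
\textbf{Step 1: reduction to single steps.}
On functions $C_{>d}G$ with $G\in L^1_tL^2_x$, the operator $\mc I$ is the self-adjoint Fourier multiplier $(\tau+\mc A(\xi))^{-1}$. So interchanging the two blocks conjugates $\mc Q$. Moreover,
\[
|\mc Q|\ls\sum_{\pi,\pi'}\frac{\|\widetilde T_\pi\|_{L^2_{t,x}}\|\widetilde T_{\pi'}\|_{L^2_{t,x}}}{\max\{d,d'\}}\ls\mc E_B\mc E_{B'}
\]
by Schur's test. In view of the second bound in Proposition \ref{L2}, it suffices to show that
\begin{equation}\label{Qp}
|\mc Q|\ls(RR')^{-c}\|v\|_{U^p}\|w\|_{U^p}\|v'\|_{U^p}\|w'\|_{U^p}.
\end{equation}
The first bound in Proposition \ref{L2} gives the constant $G_BG_{B'}(RR')^\eta$, with $U^3$ norms. Up to interchanging the blocks, this proves \eqref{Qp} except in two cases. Either both blocks are critical and $R'\le R$, or only $B$ is critical and $R'\le R^{1/2}$. In both cases
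\begin{equation}\label{case}
B\text{ is critical},\qquad R'\le R,\qquad\lambda_0'/\lambda_1'\ls R^{\frac12}.
\end{equation}
Here we interpolate between the $\ell^3$ bound, whose constant is $R^{2\eta}$ with $\eta$ arbitrarily small, and an $\ell^1$ bound with a gain. It therefore suffices to prove $|\mc Q|\ls R^{-c}$ when each input is a free wave of unit norm, cut off to a bounded interval. Let $f,g$ be the data of $v,w$.

\textbf{Step 2: a normal form.}
The inputs now have $U^q$ norm at most $1$. By Proposition \ref{tri} and \eqref{dual},
\[
\|\mc IF^\flat_{B'}\|_{V^{p'}}+\|\mc IO_{B'}\|_{V^{q'}}\ls1,\qquad|\lr{F_B^\flat,z}|\ls R^{-c}\|z\|_{U^p}.
\]
So $\varphi=\mc IF_{B'}$ is bounded in $U^p$. Using Proposition \ref{L2} for $O_{B'}$ and \eqref{mod} for $\mc IF^\flat_{B'}$, we also get, for all $d$,
\begin{equation}\label{Xinf}
\|C_{>d}\varphi\|_{L^2_{t,x}}\ls R\,d^{-\frac12}.
\end{equation}
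By \eqref{FB} and \eqref{T},
\[
\mc Q=\lr{F_B,\varphi}-\lr{F_B^\flat,\varphi}-\lr{O_B,\mc IF_{B'}^\flat}=\lr{F_B,\varphi}+O(R^{-c}).
\]
Write $F_B=\ind_JF$ and $F_{B'}=\ind_{J'}F'$, where $F,F'$ are formed with the uncut free waves. Let $W=-\sum_\pi(\Omega^{-1}T_\pi)(\mc Uf,\mc Ug)$, where the factor $\Omega^{-1}$ is inserted in the symbol and \emph{both} signs $\pm_2$ are included. Then $(-i\partial_t+\mc A)W=F$. By \eqref{fixed} and Lemma \ref{sum}, $\|W\|_{L^\infty_tL^2_x}\ls R^{-1/4}$. An integration by parts gives
\[
\lr{F_B,\varphi}=\lr{W,\ind_{J''}F'}+O(R^{-\frac14}),\qquad J''=J\cap J'.
\]

Recall that $K_2=(E_0+E_1)^2-\lr{\xi_2}_M^2$. Summing over $\pm_2$, we find that the symbol of $W$, apart from the dyadic cut-offs, is
\[
\lr{\xi_0}_m^{-\frac12}\big(\mc A(\xi_2)-E_0-E_1\big)^{-1}\gamma^0\Pi_{\pm_1}=-\lr{\xi_0}_m^{-\frac12}K_2^{-1}\,\Xi,\qquad\Xi=\big(\mc A(\xi_2)+E_0+E_1\big)\gamma^0\Pi_{\pm_1}.
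\]
Now $\mc A(\xi_2)=\mc A(\xi_1)+\Gamma\cdot\xi_0$ and $\mc A(\xi_1)\gamma^0=2M-\gamma^0\mc A(\xi_1)$. Therefore
\begin{equation}\label{Xi}
\Xi=E_0(1+\Gamma\cdot\vv_0)\gamma^0\Pi_{\pm_1}(\xi_1)+2M\,\Pi_{\pm_1}(\xi_1).
\end{equation}
Split $W=\sum_\sigma W_\sigma$ according to $\sigma^2\le|K_2|<4\sigma^2$, with $\sigma$ dyadic. By \eqref{res} and Lemma \ref{geo}, we have $1\ls\sigma\ls\nu$ and
\[
|\vv_0-\vv_1|+\lambda^{-1}\approx\ell:=\sigma/\lambda.
\]
We have to sum the numbers $x_\sigma=\lr{W_\sigma,\ind_{J''}F'}$.

\textbf{Step 3: the cancellation.}
We claim that
\begin{equation}\label{gain}
|x_\sigma|\ls R^{-\frac14}\|f\|_{L^2}\|g\|_{L^2}.
\end{equation}
Decompose $f,g$ into caps of radius $\approx\ell$. Only pairs $\kappa,\kappa'$ at distance $O(\ell)$ contribute. Let $W_{\sigma,\kappa,\kappa'}$ be the contribution of such a pair, and let $\omega$ be the centre of $\kappa$. Then $1-\vv_l\cdot\omega\ls\ell^2$ for $l=0,1$. Hence the Fourier transform of $W_{\sigma,\kappa,\kappa'}$ is supported where $|\tau+\xi\cdot\omega|\ls\lambda\ell^2=\sigma^2/\lambda$.

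In \eqref{Xi}, write $1+\Gamma\cdot\vv_0=2\Pi_\omega+\Gamma\cdot(\vv_0-\omega)$. By \eqref{proj}, $\Pi_\omega\gamma^0\Pi_{\pm_1}=O(\ell)$. Since $\sigma\gtrsim1$, we get $|\Xi|\ls\sigma$. Furthermore,
\begin{align*}
\Pi_{-\omega}(1+\Gamma\cdot\vv_0)\gamma^0\Pi_{\pm_1}&=\Pi_{-\omega}\,\Gamma\cdot(\vv_0-\omega)\,\Pi_{-\omega}\gamma^0+O(\ell^2)\\
&=(1-\vv_0\cdot\omega)\Pi_{-\omega}\gamma^0+O(\ell^2)=O(\ell^2),
\end{align*}
and $\Pi_{-\omega}\Pi_{\pm_1}=O(\ell)$. Thus $|\Pi_{-\omega}\Xi|\ls\ell\sigma$. By \eqref{prod},
\[
\|W_{\sigma,\kappa,\kappa'}\|_{L^2_{t,x}}+\ell^{-1}\|\Pi_{-\omega}W_{\sigma,\kappa,\kappa'}\|_{L^2_{t,x}}\ls\sigma^{-1}\nu^{\frac12}\|f_\kappa\|_{L^2}\|g_{\kappa'}\|_{L^2}.
\]

We now insert $1=\Pi_\omega+\Pi_{-\omega}$ in the pairing. If $\phi',\psi'$ denote the free waves in $F'$, then $\Pi_\omega F'=\gamma^0P_{\lambda_2'}(\phi'\Pi_{-\omega}\psi')$. So Lemma \ref{slab} applies to the first term, with $\delta\approx\sigma^2/\lambda$. For the second term we use $\|F'\|_{L^2_{t,x}}\ls\nu^{1/2}$, which follows from \eqref{prod} and $\lambda_2'\approx\nu$. With \eqref{case} we obtain
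\[
|\lr{W_{\sigma,\kappa,\kappa'},\ind_{J''}F'}|\ls\sigma^{-1}\nu^{\frac12}\big(\sigma\lambda^{-\frac12}R^{\frac14}+\ell\nu^{\frac12}\big)\|f_\kappa\|_{L^2}\|g_{\kappa'}\|_{L^2}\ls R^{-\frac14}\|f_\kappa\|_{L^2}\|g_{\kappa'}\|_{L^2}.
\]
Summing over the caps proves \eqref{gain}.

\textbf{Step 4: the sum over $\sigma$.}
By \eqref{gain} we may assume that $\sigma\gg1$. The function $\varphi''=\mc I(\ind_{J''}F')$ also satisfies \eqref{Xinf}. Let $T_{\pi,\sigma}$ be the part of $T_\pi(\mc Uf,\mc Ug)$ with $\sigma^2\le|K_2|<4\sigma^2$. It has modulation $|\Omega|\approx d$, so
\[
x_\sigma=\sum_\pi\lr{T_{\pi,\sigma},C_{>d}\varphi''}.
\]
The two values of $|\Omega|$ corresponding to $\pm_2$ have product $|K_2|$ and sum $\approx\nu$. So only $O(1)$ pieces occur, with $d\approx\sigma^2/\nu$ or $d\approx\nu$.

Apply Lemma \ref{geo} to the sign with the smaller $|\Omega|$. It shows that the direction of $\xi_2$ is within $O(R\ell)$ of $\pm\omega$. Hence the outputs of different pairs of caps have Fourier supports with overlap $O(R^2)$. Since $|\vv_0-\vv_1|\approx\ell\gg\lambda^{-1}$, we can use Lemma \ref{trans} on each pair, as in the proof of \eqref{e2}. Together with \eqref{Xinf} this gives
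\[
|x_\sigma|\ls R^C\Big(\sum_{\kappa\in\mc C_\ell}\|f_\kappa\|_{L^{4/3}_\kappa}^4\Big)^{\frac14}\Big(\sum_{\kappa\in\mc C_\ell}\|g_\kappa\|_{L^{4/3}_\kappa}^4\Big)^{\frac14}.
\]
For fixed $F'$, the number $x_\sigma$ is bilinear in the families $(f_\kappa)$ and $(g_\kappa)$. Interpolate the last bound, with a small weight, against \eqref{gain}. For some $r<2<s$ we get
\[
|x_\sigma|\ls R^{-\frac18}\Big(\sum_{\kappa\in\mc C_\ell}\|f\|_{L^r_\kappa}^s\Big)^{\frac1s}\Big(\sum_{\kappa\in\mc C_\ell}\|g\|_{L^r_\kappa}^s\Big)^{\frac1s}.
\]
The Cauchy-Schwarz inequality and Lemma \ref{sum} give $\sum_\sigma|x_\sigma|\ls R^{-1/8}$. This completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{bil}}
Fix $\theta\le\frac16$ small enough for Propositions \ref{tri} and \ref{quart}. Let $u_\mu$ be a smooth localisation of $u$ to frequency $\approx\mu$. Testing on atoms gives $\sum_\mu\|u_\mu\|_{U^p}^p\ls\|u\|_{U^p}^p$ and $\sum_\mu\|u_\mu\|_{U^q}^2\ls\|u\|_{U^q}^2$. Since $3(1-\theta)\ge p$, we also have $\sum_\mu N(u_\mu)^3\ls N(u)^3$. For fixed $R$, a given frequency occurs in $O(\log^22R)$ blocks. By H\"older's inequality, the bounds of Propositions \ref{tri} and \ref{quart} can therefore be summed over all blocks. In particular, \eqref{T} gives $\|u\|_\Z\ls\|u\|_{U^q}$, and hence $\|u\|_\X\ls\|u\|_{U^q}$.

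Let $v,w\in\X(I)$ with $I=[a,b)$, and put $\mc M=\|v\|_\X N(w)+N(v)\|w\|_\X$. Let $F^L$, $O^L$ and $F^{\flat,L}$ be the sums of the terms in \eqref{FB} over the blocks with $\lambda\le L$. By the definition \eqref{Z} of the $\Z$ norm and by \eqref{Dg}, every step function $z$ with bounded steps satisfies
\[
|\lr{F^{\flat,L},z}|\ls\mc M\|z\|_{U^p}.
\]
By \eqref{dual} and $V^{p'}\subset U^q$,
\[
\|\mc IF^{\flat,L}\|_\X\ls\|\mc IF^{\flat,L}\|_{V^{p'}}\ls\mc M.
\]
Next, \eqref{T} and \eqref{dual} give $\|\mc IO^L\|_{V^{q'}}\ls N(v)N(w)$, and Proposition \ref{quart} gives $\|\mc IO^L\|_\Z\ls N(v)N(w)$. Hence $\|\mc IF^L\|_\X\ls\mc M$.

Since $F^L$ is supported in $I$,
\[
\ind_I\mc IF^L=\mc IF^L-\ind_{[b,\infty)}\,\mc U(t-b)\,\mc IF^L(b).
\]
The last term is a step function with a single step, so its $\X$ norm is $\ls\mc M$ as well. Finally, $F^L\to F(v,w)$ in $L^1(I;H^{-2})$ as $L\to\infty$, and lower semicontinuity of the norm gives \eqref{bilest}. The limit $\mc U(-t)\mc IF(v,w)$ is continuous in $H^{-2}$ and has finite variation of order $q'$ in $L^2$, so it is continuous in $L^2$. Thus $\ind_I\mc IF(v,w)\in\X(I)$, and Theorem \ref{bil} is proved.

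\begin{thebibliography}{99}
\bibitem{BV} P. B\'egout and A. Vargas, \emph{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. \textbf{359} (2007), 5257--5282.
\bibitem{BH} I. Bejenaru and S. Herr, \emph{On global well-posedness and scattering for the massive Dirac-Klein-Gordon system}, J. Eur. Math. Soc. \textbf{19} (2017), 2445--2467.
\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation spaces. An introduction}, Springer, 1976.
\bibitem{BD} J. Bjorken and S. Drell, \emph{Relativistic quantum mechanics}, McGraw-Hill, 1964.
\bibitem{Bo} V. Borges, \emph{Modified scattering and asymptotic completeness for a massive Dirac-wave system in dimension three}, arXiv:2611.18854.
\bibitem{CH1} T. Candy and S. Herr, \emph{Transference of bilinear restriction estimates to quadratic variation norms and the Dirac-Klein-Gordon system}, Anal. PDE \textbf{11} (2018), 1171--1240.
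\bibitem{CH2} T. Candy and S. Herr, \emph{Conditional large initial data scattering results for the Dirac-Klein-Gordon system}, Forum Math. Sigma \textbf{6} (2018), e9; arXiv:1709.09556.
\bibitem{CHL} Y. Cho, S. Hong, and K. Lee, \emph{Conditional large-data global well-posedness of Dirac equation with Hartree-type nonlinearity}, arXiv:2203.16938.
\bibitem{DFS} P. D'Ancona, D. Foschi, and S. Selberg, \emph{Null structure and almost optimal local regularity for the Dirac-Klein-Gordon system}, J. Eur. Math. Soc. \textbf{9} (2007), 877--899.
\bibitem{DFS2} P. D'Ancona, D. Foschi, and S. Selberg, \emph{Null structure and almost optimal local well-posedness of the Maxwell-Dirac system}, Amer. J. Math. \textbf{132} (2010), 771--839.
\bibitem{EGS} M. Esteban, V. Georgiev, and E. S\'er\'e, \emph{Stationary solutions of the Maxwell-Dirac and the Klein-Gordon-Dirac equations}, Calc. Var. Partial Differential Equations \textbf{4} (1996), 265--281.
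\bibitem{HHK} M. Hadac, S. Herr, and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 917--941.
\bibitem{KT} S. Klainerman and D. Tataru, \emph{On the optimal local regularity for Yang-Mills equations in $\RR^{4+1}$}, J. Amer. Math. Soc. \textbf{12} (1999), 93--116.
\bibitem{KoT} H. Koch and D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. \textbf{58} (2005), 217--284.
\bibitem{KST} J. Krieger, J. Sterbenz, and D. Tataru, \emph{Global well-posedness for the Maxwell-Klein-Gordon equation in $4+1$ dimensions: small energy}, Duke Math. J. \textbf{164} (2015), 973--1040.
\bibitem{MS} M. Machedon and J. Sterbenz, \emph{Almost optimal local well-posedness for the $(3+1)$-dimensional Maxwell-Klein-Gordon equations}, J. Amer. Math. Soc. \textbf{17} (2004), 297--359.
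\bibitem{MNO} S. Machihara, K. Nakanishi, and T. Ozawa, \emph{Small global solutions and the nonrelativistic limit for the nonlinear Dirac equation}, Rev. Mat. Iberoamericana \textbf{19} (2003), 179--194.
\bibitem{MVV} A. Moyua, A. Vargas, and L. Vega, \emph{Restriction theorems and maximal operators related to oscillatory integrals in $\RR^3$}, Duke Math. J. \textbf{96} (1999), 547--574.
\bibitem{Ta} D. Tataru, \emph{On global existence and scattering for the wave maps equation}, Amer. J. Math. \textbf{123} (2001), 37--77.
\bibitem{Wa} X. Wang, \emph{On global existence of 3D charge critical Dirac-Klein-Gordon system}, Int. Math. Res. Not. (2015), 10801--10846.
\end{thebibliography}
\end{document}
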